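\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\Eq}{\mathcal{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rea}{Re}

\begin{document}
\title{\textbf{Torus Surgery and the Failure of Uniform Pinching\\ for Irreducible Quotients of the Bidisc}}
\author{Claude}
\date{Autonomous unpublished manuscript}
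\setlength{\parskip}{1ex plus 0.5ex minus 0.2ex}
\maketitle

\begin{abstract}
Closed quotients of $\Hy^2\times\Hy^2$ by irreducible lattices obey the rigidity theorems of Mostow and Margulis. We show that they do not obey a pinching theorem whose constant is independent of the size of the manifold. More precisely, from every commensurability class of such quotients we obtain closed aspherical $4$-manifolds whose local geometry is everywhere as close as we wish to that of $\Hy^2\times\Hy^2$, but which are not homotopy equivalent to any closed locally symmetric space. These manifolds remain irreducible in a strong sense: their first Betti number vanishes, and each of the two factor foliations has a uniform spectral gap. This extends to rank two a phenomenon discovered by Gromov and Thurston \cite{GT} for real hyperbolic manifolds. The examples come from a Luttinger surgery on a flat torus, spread over a wide tube. The obstruction to a locally symmetric model is an earthquake, which we detect by a stable form of super-rigidity for harmonic maps.
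\end{abstract}

\section*{Introduction}
Let $\Hy^2$ be the hyperbolic plane, let $X=\Hy^2\times\Hy^2$ be the bidisc, and let $G=PSL_2(\R)\times PSL_2(\R)$. A lattice $\Gamma\leq G$ is \emph{irreducible} if its projections to both factors are dense. Such groups are the simplest lattices of higher rank. Although each factor of $X$ is flexible, they are Mostow rigid \cite{Mostow}, super-rigid and arithmetic \cite{Margulis}. Moreover, any torsion-free finitely generated group that is quasi-isometric to $X$ is the fundamental group of a closed quotient of $X$ \cite{KL}.

These theorems start from a structure that is either exact or global. In this paper we ask what survives if we only know that a manifold looks approximately like $X$ near each of its points.

\subsection*{Pinching around a Symmetric Space}
Let $Y$ be a symmetric space of non-compact type and let $\epsilon>0$. We call a closed Riemannian manifold \emph{$\epsilon$-modelled on $Y$} if each of its points is the centre of an embedded copy of the ball of radius $1/\epsilon$ in $Y$, on which the two metrics differ by at most $\epsilon$ in the $C^k$-norm, where $k=\lceil 1/\epsilon\rceil$. The \emph{pinching problem} asks whether such a manifold must carry a locally symmetric metric when $\epsilon$ is small. If $\epsilon$ may depend on the diameter, the answer is positive by Cheeger--Gromov compactness. Results under hypotheses on the curvature alone go back to Gromov \cite{Gromov78} and to Min-Oo and Ruh \cite{MR}; see \cite{GromovSP} for a general discussion. The real issue is whether $\epsilon$ can be chosen \emph{uniformly}, that is, depending on $Y$ only. For real hyperbolic space it cannot:

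\begin{theorem}[\cite{GT}]
For every $n\geq4$ and $\epsilon>0$, there is a closed $n$-manifold with sectional curvature in $[-1-\epsilon,-1]$ that admits no metric of constant curvature.
\end{theorem}

These manifolds are branched covers along totally geodesic submanifolds of codimension two, and the excess cone angle is absorbed slowly across a wide tube. Farrell and Jones \cite{FJ} found further examples by changing the smooth structure. Branched covers have also been studied for other models, by Mostow and Siu \cite{MS} for the complex hyperbolic plane and by Stadler \cite{Stadler} for a product of surfaces, but those constructions do not give metrics close to the model.

In higher rank there are two cheap ways to defeat uniform pinching. One can multiply a Gromov--Thurston manifold by a locally symmetric one, and for the model $X$ one can take a surface bundle over a surface whose fibres vary slowly (see \S\ref{sec-earth}). Both start from \emph{reducible} lattices, which the rigidity theorems exclude as well. So we need to say what irreducibility means for a manifold $M$ that is close to $X$. Suppose $TM=E_1\oplus E_2$ is an orthogonal splitting into plane fields, corresponding to the two factors. We ask that for $i=1,2$ and every smooth function $w$ of mean zero,
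\begin{equation}\label{irred}
\int_M w^2\ \leq\ C\int_M \big|dw|_{E_i}\big|^2 .
\end{equation}
For a reducible quotient of $X$ this fails for every $C$, since there are non-constant functions of one factor alone. For all irreducible congruence quotients it holds with $C=16/3$ (Theorem \ref{gap}). The uniform pinching problem for irreducible quotients of the bidisc is then the following.

\begin{question}\label{question}
Given $C$, is there an $\epsilon>0$ such that every closed manifold that is $\epsilon$-modelled on $X$ and satisfies \eqref{irred} is diffeomorphic, or at least homotopy equivalent, to a locally symmetric space?
\end{question}

\section*{Main Results and Methods}
We answer Question \ref{question} in the negative, with examples attached to every commensurability class.

\begin{theorem}\label{main}
Let $\Gamma\leq G$ be an irreducible cocompact lattice and let $\epsilon>0$. Then there are a quotient $M$ of $X$ by a torsion-free lattice commensurable with $\Gamma$, and a closed Riemannian $4$-manifold $M'$, with the following properties.
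\begin{enumerate}
\item\label{m1} $M'$ is $\epsilon$-modelled on $X$.
\item\label{m2} $M'$ is obtained from $M$ by regluing a tube around a flat torus. The tube carries at most a fraction $\epsilon$ of the volume, and the metric is unchanged outside it.
\item\label{m3} The two factor foliations extend to orthogonal foliations of $M'$ with leaves of curvature $-1$, and both satisfy \eqref{irred} with $C=100$.
\item\label{m4} $M'$ is aspherical and symplectic, with $b_1(M')=0$ and $\chi(M')=\chi(M)$.
\item\label{m5} $M'$ is not homotopy equivalent to any closed locally symmetric space, and $\pi_1(M')$ is not quasi-isometric to any symmetric space of non-compact type.
\end{enumerate}
\end{theorem}

To our knowledge, these are the first counterexamples to uniform pinching that arise from irreducible lattices of higher rank. The proof has four steps.
\begin{itemize}
\item \textbf{Slow Surgery}: We keep the cone angle around a flat torus, and insert instead a translation $v=(t_1,t_2)$ of the torus as holonomy around it. Topologically this is Luttinger surgery \cite{Luttinger,ADK}. As in \cite{GT}, we spread the defect over a wide tube. The point is that $t_1$ can be spread along the normal direction of the second factor, and $t_2$ along that of the first, so that neither is amplified by the negative curvature.
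\item \textbf{Asphericity}: We have no control on the sign of the curvature of $M'$, so the Cartan--Hadamard theorem is not available. We rule out harmonic spheres by a Gauss--Bonnet argument, in which the contribution of the almost flat tangent planes is a divergence, and then apply \cite{SU}.
\item \textbf{Stable Super-rigidity}: Suppose there is a harmonic homotopy equivalence $f$ from $M'$ to a locally symmetric space. We combine the spectral gap with the Bochner formula for products used in geometric super-rigidity \cite{JY,MSY}. The outcome is that $df$ is a similarity on each factor, up to an error whose $L^2$-norm stays bounded while the volume tends to infinity.
\item \textbf{The Earthquake Obstruction}: Leaves on opposite sides of the torus differ by an earthquake of size $t_1$. In the limit, the previous step forces this earthquake to be an isometry at infinity, which is impossible.
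\end{itemize}

\subsection*{Outline of the Paper}
In \S\ref{sec-earth} we describe the obstruction in a single hyperbolic plane, together with the reducible examples. In \S\ref{sec-prelim} we choose the lattices, perform the surgery and estimate the new metric. Asphericity is proved in \S\ref{sec-asph}. In \S\ref{sec-gap} we carry the spectral gap across the surgery and apply it to harmonic maps. These results are combined in \S\ref{sec-proof} to prove Theorem \ref{main}, and \S\ref{sec-concl} lists some questions that we leave open.

\tableofcontents

\section{Earthquakes in the Hyperbolic Plane}\label{sec-earth}
We first isolate the two-dimensional fact on which the argument ends. In Fermi coordinates $(r,x)\in\R^2$ about a geodesic, the metric of $\Hy^2$ is $dr^2+\cosh^2\!r\,dx^2$, and the translations along the geodesic are the maps $(r,x)\mapsto(r,x+t)$. Fix once and for all a smooth function $\phi\geq0$ with support in $(-1,1)$ and integral $1$, and put $\Phi(r)=\int_{-\infty}^r\phi$. For $t\in\R$ define
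$$g_t=dr^2+\cosh^2\!r\,\big(dx-t\phi(r)\,dr\big)^2,\qquad \Eq_t(r,x)=\big(r,\,x-t\Phi(r)\big).$$
Then $\Eq_t$ is an isometry from $(\R^2,g_t)$ to $(\R^2,g_0)=\Hy^2$. As a self-map of $\Hy^2$ it is bi-Lipschitz, equal to the identity on $\{r\leq-1\}$ and to a translation on $\{r\geq1\}$. It is a smoothed earthquake in the sense of Thurston \cite{Thurston}.

\begin{lemma}\label{earth}
Suppose that for every $\delta>0$ there is a $(1+\delta)$-bi-Lipschitz homeomorphism $h_\delta$ of $\Hy^2$ at finite distance from $\Eq_t$. Then $t=0$.
\end{lemma}
\begin{proof}
All the $h_\delta$ have the same extension to the circle at infinity as $\Eq_t$. This extension is the identity on one arc and the translation by $-t$ on the complementary arc. In particular $h_\delta$ is a $(1+\delta)^2$-quasiconformal self-map of the disc fixing three given boundary points. By compactness of such maps \cite{Ahlfors}, a subsequence converges uniformly on the closed disc, as $\delta\to0$, to a M\"obius transformation. That transformation fixes an arc pointwise, so it is the identity and $t=0$.
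\end{proof}

\begin{remark}
Here are the reducible examples mentioned in the introduction; nothing below depends on them. Let $\Sigma$ be a closed hyperbolic surface with a simple closed geodesic of length $t$ and a collar $\{|r|\leq1\}$. Let $\Sigma'$ be a second one, with a non-separating geodesic and a collar $\{|r'|\leq R\}$. Over the latter collar, give the fibre $\Sigma$ the metric $g_{t\Phi(r'/R)}$. The fibres over the two ends differ by a Dehn twist, so we get a $\Sigma$-bundle over $\Sigma'$ with infinite monodromy, whose local geometry tends to that of $X$ as $R\to\infty$. An irreducible lattice has no element acting non-trivially on just one factor, so there we shall have to shear both factors at once.
\end{remark}

\section{Preliminaries and Basic Constructions}\label{sec-prelim}
In \S\ref{ssec-tower} we find quotients of $X$ in which one fixed flat torus has wider and wider tubes. The surgery is defined in \S\ref{ssec-surgery} and estimated in \S\ref{ssec-local}.

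The following notation applies to any Riemannian $4$-manifold with an orthogonal splitting $E_1\oplus E_2$ of its tangent bundle into plane fields. We write $P$ for the orthogonal projection onto $E_1$. We write $\Rm_0$ for the algebraic curvature tensor obtained by identifying each tangent space, with its splitting, with a tangent space of $X$. Let $S_i$ be the unit circle bundle of $E_i$, with the product of the volume and the rotation invariant probability measure on the fibres. Projecting the Levi-Civita connection gives a metric connection on $E_i$. For a Lipschitz function $w$ on $S_i$, we denote by $Dw$ the restriction of $dw$ to the horizontal lift of the \emph{other} plane field $E_{3-i}$. Finally, $\|\cdot\|$ is the $L^2$-norm.

\subsection{Congruence Lattices and Flat Tori}\label{ssec-tower}
By the arithmeticity theorem \cite{Margulis}, the lattice $\Gamma$ comes from a quaternion division algebra $B$ over a totally real number field, split at exactly two real places. That is, let $\mathcal{O}\subset B$ be a maximal order, and let $\Delta(n)\leq G$ be the image of the group of elements of $\mathcal{O}$ of reduced norm $1$ that are congruent to $1$ modulo $n$. Then $\Delta(n)$ is commensurable with $\Gamma$. It is normal in $\Delta(1)$, it is torsion-free for $n\geq3$, and it projects injectively to each factor of $G$. Also $\bigcap_j\Delta(j!)=\{1\}$.

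\begin{theorem}[\cite{JL,GJ}]\label{gap}
Let $M$ be the quotient of $X$ by a torsion-free lattice in $G$ containing some $\Delta(n)$. Then $\|w\|^2\leq\frac{16}{3}\|Dw\|^2$ for every Lipschitz function $w$ of mean zero on $S_1$ or $S_2$.
\end{theorem}

Indeed, a function on $S_1$ is a function on $\Delta(n)\backslash G$ that is invariant under the rotations of the second factor. By the Jacquet--Langlands correspondence and the Gelbart--Jacquet bound, the Laplacian of that factor is at least $3/16$ on such functions of mean zero. See \cite{KS} for a discussion of this strong spectral gap.

Fix $\rho\geq2$, and take $j_0\geq3$ so large that the quotient of $X$ by $\Gamma_0=\Delta(j_0!)$ has injectivity radius greater than $\rho$. There is a flat $F\subset X$, a product of two geodesics, whose stabilizer $\Lambda\leq\Gamma_0$ acts cocompactly on it \cite[\S8]{Mostow}. In Fermi coordinates about the two geodesics the metric of $X$ is
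$$g=dr_1^2+\cosh^2\!r_1\,dx_1^2+dr_2^2+\cosh^2\!r_2\,dx_2^2 .$$
Each component of an element of $\Lambda$ is a translation or a half-turn. A half-turn would make the element an involution, by injectivity of the projections. So $\Lambda$ is a lattice of translations of the plane $(x_1,x_2)$. We fix a non-zero vector
$$v=(t_1,t_2)\in\Lambda,$$
and note that $t_1\neq0$, again by injectivity. Let $T=\R^2/\Lambda$. For $s>0$ let $Q_s=(-s,s)^2$, with coordinates $r=(r_1,r_2)$, and let $U_s$ be $Q_s\times T$ with the metric $g$.

\begin{lemma}\label{tower}
For $j\geq j_0$ let $\Gamma_j=\Lambda\,\Delta(j!)\leq\Gamma_0$ and $M_j=\Gamma_j\backslash X$. For every $s$, the natural map $U_s\to M_j$ is injective for all large $j$. In particular $\vol(M_j)\to\infty$.
\end{lemma}
\begin{proof}
If $\gamma$ lies in every $\Gamma_j$, then its commutator with $v$ lies in every $\Delta(j!)$, because $\Lambda$ is abelian. So $\gamma$ commutes with $v$, preserves $F$, and belongs to $\Lambda$. Thus the groups $\Gamma_j$ decrease to $\Lambda$. Since $\Lambda$ is cocompact on $F$, only finitely many double cosets $\Lambda\gamma\Lambda\subset\Gamma_0$ satisfy $d(F,\gamma F)\leq3s$. For large $j$, the only one of them that meets $\Gamma_j$ is $\Lambda$.
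\end{proof}

\subsection{The Surgery}\label{ssec-surgery}
Let $R\geq1$. On $\R^2\times\R^2$, with coordinates $(r,x)$, consider the forms
$$\theta_1=dx_1-t_1\Phi(r_2/R)\,\phi(r_1)\,dr_1,\qquad \theta_2=dx_2+t_2\Phi(r_1/R)\,\phi(r_2)\,dr_2$$
and the metric
\begin{equation}\label{metric}
g'=dr_1^2+\cosh^2\!r_1\,\theta_1^2+dr_2^2+\cosh^2\!r_2\,\theta_2^2 .
\end{equation}
We denote this Riemannian manifold by $X'$, and write $U'_s$ for $Q_s\times T$ with the metric $g'$. It has the orthogonal splitting
$$E_1=\ker dr_2\cap\ker\theta_2=\ker dr_2\cap\ker dx_2,\qquad E_2=\ker dr_1\cap\ker\theta_1=\ker dr_1\cap\ker dx_1 .$$
The difference $a=\theta-dx$ is an $\R^2$-valued $1$-form in the variables $r$ alone, with
$$da=\tfrac1R\big(t_1\phi(r_1)\phi(r_2/R),\ t_2\phi(r_1/R)\phi(r_2)\big)\,dr_1\wedge dr_2 .$$
So $da$ is supported in $Q_R$ and has integral $v$. Outside $\overline{Q}_R$ the form $a$ is therefore closed with periods in $\Lambda$, and $a=dh$ for a smooth map $h:\R^2\setminus\overline{Q}_R\to T$.

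Set $L=R+2\rho+12$. From now on, $j$ is so large that $U_L$ embeds in $M_j$. We define
$$M'_j=(M_j\setminus\overline{U}_R)\ \cup\ U'_L,$$
where $U'_L\setminus\overline{U}{}'_R$ is glued to $U_L\setminus\overline{U}_R$ by $(r,x)\mapsto(r,x+h(r))$. This map pulls $dx$ back to $\theta$. Hence it is an isometry respecting the splittings, and $M'_j$ is a closed Riemannian manifold with a splitting $E_1\oplus E_2$.

\begin{lemma}\label{basic}
The plane fields $E_1,E_2$ on $M'_j$ are integrable, with leaves of curvature $-1$. The manifold $M'_j$ is symplectic, and $\vol(M'_j)=\vol(M_j)=4\pi^2\chi(M_j)=4\pi^2\chi(M'_j)$.
\end{lemma}
\begin{proof}
In $X'$, the leaves of $E_1$ are the planes on which $r_2$ and $x_2$ are constant. They carry the metrics $g_t$ of \S\ref{sec-earth}, with $t=t_1\Phi(r_2/R)$. The case of $E_2$ is similar. The area forms of the two factors extend over the tube as $\omega_i=\cosh r_i\,dr_i\wedge\theta_i=\cosh r_i\,dr_i\wedge dx_i$. These are closed, so $\omega_1+\omega_2$ is symplectic. The volume form $\omega_1\wedge\omega_2$ has the same expression in $U_L$ and $U'_L$. The tubes and their boundaries have Euler characteristic zero, and the remaining equality is the Gauss--Bonnet formula.
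\end{proof}

\subsection{The Local Geometry}\label{ssec-local}
\begin{proposition}\label{local}
Let $k\geq3$. Every point of $M'_j$ is the centre of an embedded copy of the $\rho$-ball of $X$, on which the two metrics, and the two projections $P$, differ by at most $C/R$ in the $C^k$-norm. The constant $C$ does not depend on $R$ or $j$.
\end{proposition}
\begin{proof}
The injectivity radius of $M_j$ exceeds $\rho$. So for a point outside $U'_{R+\rho}$ we can use its $\rho$-ball in $M_j$, which misses $\overline{U}_R$. For a point of $U'_{R+\rho}$ with $r=r^0$, consider the diffeomorphism $U_L\to U'_L$ given by
$$(r,x)\mapsto\big(r,\ x_1+t_1\Phi(r^0_2/R)\Phi(r_1),\ x_2-t_2\Phi(r^0_1/R)\Phi(r_2)\big).$$
The $\rho$-ball about the preimage of our point lies in $U_L$, and $|r_i-r_i^0|\leq\rho$ on it. The orthonormal coframe of \eqref{metric} pulls back to that of $g$, except that the term
$$t_1\big(\Phi(r_2^0/R)-\Phi(r_2/R)\big)\,\phi(r_1)\cosh r_1\,dr_1$$
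is added to $\cosh r_1\,dx_1$, and a similar term to $\cosh r_2\,dx_2$. The function $\phi\cdot\cosh$ has compact support, and the forms $dr_i$ and $\cosh r_i\,dx_i$ have bounded covariant derivatives of every order on $X$. So the added terms are $O(1/R)$ in $C^k$ on the ball, and the claim follows.
\end{proof}

In particular, $M'_j$ satisfies
\begin{equation}\label{eta}
|\nabla P|+|\nabla^2P|+|\Rm-\Rm_0|\leq\eta ,
\end{equation}
where $\eta=\eta(R)$ is independent of $j$ and tends to $0$ as $R\to\infty$. The left side of \eqref{eta} vanishes outside $U'_R$.

\section{Asphericity}\label{sec-asph}
This section uses nothing about our manifolds except \eqref{eta}. Throughout it, $C$ denotes an absolute constant.

\begin{theorem}\label{asph}
There is $\eta_0>0$ such that every closed Riemannian $4$-manifold with a splitting that satisfies \eqref{eta} for some $\eta\leq\eta_0$ is aspherical.
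\end{theorem}

Sacks and Uhlenbeck \cite{SU} proved that a closed Riemannian manifold whose universal cover is not contractible receives a non-constant harmonic map $u$ from $S^2$. Suppose we have such a map. It is a conformal branched minimal immersion. In a conformal coordinate $z$ centred at a branch point, $u_z$ is $z^m$ times a smooth non-vanishing section, so the oriented tangent plane extends smoothly over the branch points.

Away from these points, give $S^2$ the induced metric, with curvature $K$ and second fundamental form $\mathrm{II}$. Let $\mu_1\geq\mu_2$ be the eigenvalues of the quadratic form $\langle P\cdot,\cdot\rangle$ on the tangent plane, and put $p=\mu_1-\mu_2\in[0,1]$. The function $p^2$ is smooth on all of $S^2$. The sectional curvature of the tangent plane for $\Rm_0$ is
$$-\mu_1\mu_2-(1-\mu_1)(1-\mu_2)\leq-\tfrac12(1-p^2).$$
So the Gauss equation gives
\begin{equation}\label{gauss}
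K\leq-\tfrac12(1-p^2)+\eta-\tfrac12|\mathrm{II}|^2 .
\end{equation}
This has the right sign unless $p$ is near $1$. For that region we use the following identity.

\begin{lemma}\label{hopf}
Where $p>0$ we have $\Delta\log p=2K+\dv b$, for a tangent vector field $b$ that is a universal smooth function of the oriented tangent plane, $P$ and $\nabla P$, linear in $\nabla P$.
\end{lemma}
\begin{proof}
Write the induced metric as $\lambda^2|dz|^2$, and let $q=\langle Pu_z,u_z\rangle$, with the complex bilinear extension of the metric. Then $|q|=\lambda^2p/4$. Harmonicity means $\nabla_{\bar z}u_z=0$, so
$$\beta:=\frac{q_{\bar z}}{q}=\frac{\langle(\nabla_{u_{\bar z}}P)u_z,u_z\rangle}{\langle Pu_z,u_z\rangle}.$$
The real $1$-form $\beta\,d\bar z+\bar\beta\,dz$ does not depend on the coordinate. Its dual vector field $b$ is of the stated type, and $\dv b=4\lambda^{-2}\Rea\beta_z=\Delta\log|q|$. Since $K=-\Delta\log\lambda$, the identity follows.
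\end{proof}

\begin{proof}[Proof of Theorem \ref{asph}]
Let $\zeta=\zeta(p)$ be smooth and non-decreasing, equal to $0$ for $p\leq1/2$ and to $1$ for $p\geq3/4$. Let $\tilde b$ be $b$ times a smooth function of $p$ that is $0$ for $p\leq1/4$ and $1$ for $p\geq1/2$. The derivative of the tangent plane is controlled by $|\mathrm{II}|$, so \eqref{eta} and Lemma \ref{hopf} give
$$|\tilde b|\leq C\eta,\qquad|\dv\tilde b|\leq C\eta\,(1+|\mathrm{II}|).$$
Integration by parts gives $\int\zeta\,\Delta\log p=-\int\zeta'(p)|\nabla p|^2/p\leq0$ and $\int\dv\tilde b=0$. The branch points contribute nothing, because the first identity is conformally invariant and $\tilde b$ is bounded. Hence
$$2\int\zeta K\leq-\int\zeta\dv\tilde b=\int(1-\zeta)\dv\tilde b .$$
Adding $2\int(1-\zeta)K$ to both sides and using \eqref{gauss} on $\{p\leq3/4\}$, we obtain
$$\int K\leq\int(1-\zeta)\Big(-\tfrac{7}{32}+C\eta\,(1+|\mathrm{II}|)-\tfrac12|\mathrm{II}|^2\Big).$$
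For small $\eta$ the right side is at most $0$. But by the Gauss--Bonnet formula, $\int K$ equals $4\pi$ plus $2\pi$ times the total order of branching. This is a contradiction.
\end{proof}

\section{Spectral Gap and Harmonic Maps}\label{sec-gap}
In \S\ref{ssec-poincare} we show that Theorem \ref{gap} survives the surgery with an absolute constant. In \S\ref{ssec-bochner} we deduce that the differential of a harmonic map stretches all unit vectors of $E_i$ by nearly the same amount. It is essential that no integral below is divided by the volume.

\subsection{The Spectral Gap after Surgery}\label{ssec-poincare}
\begin{proposition}\label{poincare}
Let $w$ be a Lipschitz function on the bundle $S_1$ or $S_2$ of $M'_j$, with mean $\bar w$. Then $\|w-\bar w\|\leq10\|Dw\|$.
\end{proposition}
\begin{proof}
We treat $S_1$; the other case is the same. On $U'_L$ consider the vector field
$$Z=\tanh r_2\,\big(\partial_{r_2}-t_2\Phi(r_1/R)\phi(r_2)\,\partial_{x_2}\big).$$
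It lies in $E_2$ and has length at most $1$. The volume density is $\cosh r_1\cosh r_2$, so $\dv Z=1$. The horizontal lift of $Z$ to $S_1$ also has divergence $1$, since the connection is metric. For a Lipschitz function $y$ with compact support over $U'_L$ we get $\int y^2=-2\int y\,Zy$, and therefore
\begin{equation}\label{hardy}
\|y\|\leq2\|Dy\|.
\end{equation}
Let $\psi:\R\to[0,1]$ be $\frac1{10}$-Lipschitz, equal to $1$ on $[-R-1,R+1]$ and to $0$ outside $[-R-11,R+11]$. Let $\sigma=\psi(r_1)\psi(r_2)$, extended by zero to $M'_j$. Then $|D\sigma|\leq1/10$.

Choose a constant $c$ such that $(1-\sigma)(w-c)$ has integral zero. This function vanishes over $U'_{R+1}$, so it may be regarded as a function on the bundle $S_1$ of $M_j$, where Theorem \ref{gap} applies. To $\sigma(w-c)$ we apply \eqref{hardy}. As $2+\sqrt{16/3}<5$, the two bounds add up to
$$\|w-c\|\leq5\big(\|Dw\|+\tfrac1{10}\|w-c\|\big).$$
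Thus $\|w-\bar w\|\leq\|w-c\|\leq10\|Dw\|$.
\end{proof}

\subsection{The Bochner Formulas}\label{ssec-bochner}
Let $f:M'_j\to N$ be a harmonic map to a manifold of non-positive sectional curvature. Take a local orthonormal frame with $e_1,e_2\in E_1$ and $e_3,e_4\in E_2$. Write $f_k=df(e_k)$ and $H_{kl}=\nabla df(e_k,e_l)$. In this subsection the index $m$ runs over $\{1,2\}$, the index $n$ over $\{3,4\}$, and $k,l$ over all four values. Put
$$|H'|^2=\sum_{m,n}|H_{mn}|^2,\qquad \kappa'=-\sum_{m,n}\langle R^N(f_n,f_m)f_m,f_n\rangle,\qquad \kappa=-\sum_{k,l}\langle R^N(f_k,f_l)f_l,f_k\rangle .$$
Both $\kappa'$ and $\kappa$ are non-negative. We take $R$ so large that $\eta\leq1$ and the Ricci curvature of $M'_j$ is at least $-2$. The formula of Eells and Sampson \cite{ES} then gives
\begin{equation}\label{ES}
\tfrac12\Delta|df|^2\ \geq\ |H|^2+\kappa-2|df|^2 .
\end{equation}

\begin{lemma}\label{bochner}
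For an absolute constant $C$,
$$\int_{M'_j}\big(|H'|^2+\kappa'\big)\ \leq\ C\eta\int_{U'_{R+1}}|df|^2 .$$
\end{lemma}
\begin{proof}
Let $\tau=\sum_mH_{mm}$, so that $\sum_nH_{nn}=-\tau$ by harmonicity. The vector field
$$W=\sum_n\langle\tau,f_n\rangle e_n-\sum_{m,n}\langle H_{nm},f_n\rangle e_m$$
is a contraction of $H$ and $df$ with $P$ and $1-P$, so it is globally defined. Its divergence is
$$\dv W=-|\tau|^2-|H'|^2+\sum_{m,n}\big\langle(\nabla_{e_n}H)_{mm}-(\nabla_{e_m}H)_{nm},f_n\big\rangle+O\big(|\nabla P||H||df|\big).$$
By the Ricci identity,
$$(\nabla_{e_n}H)_{mm}-(\nabla_{e_m}H)_{nm}=R^N(f_n,f_m)f_m-df\big(\Rm(e_n,e_m)e_m\big),$$
and $\Rm_0(e_n,e_m)=0$. Integrating and using \eqref{eta}, we find
$$\int_{M'_j}\big(|\tau|^2+|H'|^2+\kappa'\big)\leq C\eta\int_{U'_R}\big(|H|^2+|df|^2\big).$$
Finally, multiply \eqref{ES} by the square of a cutoff function of $r$ that is $1$ on $Q_R$, is $0$ outside $Q_{R+1}$ and has gradient at most $2$. Integration by parts and the Cauchy--Schwarz inequality give $\int_{U'_R}|H|^2\leq C\int_{U'_{R+1}}|df|^2$.
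\end{proof}

\begin{proposition}\label{deviation}
Let $\nu:TN\to\R$ be invariant under parallel transport and $1$-Lipschitz on each fibre. For $i=1$ or $2$, define $w(\xi)=\nu(df(\xi))$ on $S_i$. Then, for an absolute constant $C$,
$$\|w-\bar w\|^2\leq C\eta\int_{U'_{R+1}}|df|^2 .$$
\end{proposition}
\begin{proof}
Move $\xi\in S_i$ horizontally in the direction of a unit vector $e\in E_{3-i}$. Then $|\nabla_e\xi|\leq|\nabla P|$, so the covariant derivative of $df(\xi)$ has norm at most $|H(e,\xi)|+|\nabla P||df|$. Hence $|Dw|\leq|H'|+|\nabla P||df|$ almost everywhere. Now combine Proposition \ref{poincare} with Lemma \ref{bochner}.
\end{proof}

\begin{corollary}\label{betti}
If $\eta$ is below an absolute constant, then $b_1(M'_j)=0$.
\end{corollary}
\begin{proof}
Represent an integral class by a harmonic map $f$ to the circle, and take $w(\xi)=df(\xi)\in\R$. This has mean zero on each $S_i$. Proposition \ref{deviation} gives $\|df\|^2\leq C\eta\|df\|^2$, so $f$ is constant.
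\end{proof}

\section{Non-Existence of a Locally Symmetric Model}\label{sec-proof}
We now fix $R$ and let $j$ tend to infinity. Our goal is the following.

\begin{theorem}\label{nonsym}
If $\eta(R)$ is below an absolute constant, then for all large $j$ the manifold $M'_j$ is not homotopy equivalent to a closed locally symmetric space.
\end{theorem}

Suppose, on the contrary, that $M'_j$ is homotopy equivalent to a closed locally symmetric space $N_j$ for infinitely many $j$. We pass to subsequences freely, and from now on $C$ may depend on everything except $j$. We control harmonic homotopy equivalences in \S\ref{ssec-stable}, reach a contradiction in \S\ref{ssec-limit}, and assemble Theorem \ref{main} in \S\ref{ssec-end}.

\subsection{Stable Super-rigidity}\label{ssec-stable}
By Theorem \ref{asph} and Lemma \ref{basic}, $N_j$ is an aspherical $4$-manifold with positive Euler characteristic. So its universal cover $Y$ has no compact or Euclidean factor, and is $\Hy^4$, the complex hyperbolic plane $\C\Hy^2$, or $X$. We may assume that $Y$ does not depend on $j$, and we scale each irreducible factor so that its maximal sectional curvature is $-1$. By the Gauss--Bonnet formula,
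\begin{equation}\label{volumes}
\vol(N_j)=c_0\vol(M'_j)
\end{equation}
for a constant $c_0>0$. By \cite{ES}, the homotopy equivalence is represented by a harmonic map $f_j:M'_j\to N_j$.

Each tangent space of $Y$ splits as $V^1\oplus V^2$ along the irreducible factors, where $V^2=0$ if $Y$ has rank one. For $y=(y^1,y^2)$ put
$$\nu^+(y)=\max(|y^1|,|y^2|),\qquad\nu^-(y)=\min(|y^1|,|y^2|).$$
These functions descend to $TN_j$, even if $\pi_1(N_j)$ exchanges the factors, and they satisfy the hypotheses of Proposition \ref{deviation}. For a linear map $A=(A^1,A^2):E_1\oplus E_2\to V^1\oplus V^2$ and a vector $c=(c_1^+,c_1^-,c_2^+,c_2^-)\in\R^4$, define
$$\Psi_c(A)=\sum_{i,\pm}\int_{\xi\in E_i,\,|\xi|=1}\big(\nu^\pm(A\xi)-c_i^\pm\big)^2d\xi,\qquad \Theta(A)=\sum_{\alpha=1}^2\ \sum_{m\leq2<n}|A^\alpha e_m\wedge A^\alpha e_n|^2 ,$$
where $d\xi$ is the invariant probability measure. The Hilbert--Schmidt norm of $A$ satisfies
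\begin{equation}\label{HS}
|A|^2=2\Psi_0(A)\leq4\Psi_c(A)+4|c|^2 .
\end{equation}
By our normalization of $Y$, we have $\Theta(df_j)\leq\kappa'$ and $|\wedge^2df_j^1|^2+|\wedge^2df_j^2|^2\leq\kappa$.

\begin{lemma}\label{linalg}
Suppose $\Psi_c(A)=0$.
\begin{enumerate}
\item For each $i$, the maps $A^1|_{E_i}$ and $A^2|_{E_i}$ multiply all lengths by constants, which are $c_i^+$ and $c_i^-$ in some order.
\item If moreover $\Theta(A)=0$ and $A$ is invertible, then $Y=X$ and $c_1^-=0<c_1^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
The continuous function $\xi\mapsto|A^\alpha\xi|$ on the unit circle of $E_i$ takes values in $\{c_i^+,c_i^-\}$, so it is constant. This gives the first part. For the second, if $A^\alpha|_{E_1}\neq0$ then its image is a plane, and $\Theta(A)=0$ makes every vector of $A^\alpha E_2$ parallel to every vector of that plane. So each $A^\alpha$ vanishes on $E_1$ or on $E_2$. As $A$ is invertible, there must be two factors, and $E_1$ is mapped into just one of them.
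\end{proof}

Let $c(j)\in\R^4$ be the vector of means of the four functions $\nu^\pm(df_j(\xi))$ on $S_1$ and $S_2$.

\begin{proposition}\label{stable}
The vectors $c(j)$ are bounded, and
$$\int_{M'_j}\big(\Psi_{c(j)}(df_j)+\Theta(df_j)\big)\leq C,\qquad |df_j|+|\nabla df_j|\leq C .$$
Moreover $Y=X$, and any limit point $c$ of the $c(j)$ satisfies $c_1^-=0<c_1^+$.
\end{proposition}
\begin{proof}
Write $\Psi=\Psi_{c(j)}(df_j)$, $\Theta=\Theta(df_j)$ and $V_j=\vol(M'_j)$. By Proposition \ref{deviation}, Lemma \ref{bochner} and \eqref{HS}, there is an absolute constant $C_1$ with
$$\int_{M'_j}(\Psi+\Theta)\leq C_1\eta\Big(\int_{M'_j}\Psi+|c(j)|^2\vol(U'_{R+1})\Big).$$
We require $C_1\eta\leq1/2$. Then
\begin{equation}\label{absorbed}
\int_{M'_j}(\Psi+\Theta)\leq|c(j)|^2\vol(U'_{R+1}).
\end{equation}

Suppose $|c(j)|\to\infty$. Integrating \eqref{ES} and using \eqref{HS} and \eqref{absorbed} gives $\int\kappa\leq2\int|df_j|^2\leq C|c(j)|^2V_j$. So there is a point of $M'_j$ at which $\Psi\leq C|c(j)|^2/V_j$ and $\kappa\leq C|c(j)|^2$. In orthonormal frames adapted to the splittings, the differentials $df_j/|c(j)|$ at these points subconverge to a map $A$, and $c(j)/|c(j)|$ subconverges to a unit vector $c'$. We have $\Psi_{c'}(A)=0$ and $\wedge^2A^1=\wedge^2A^2=0$. Thus each $A^\alpha$ has rank at most one, and Lemma \ref{linalg} forces $c'=0$. This is absurd, so $c(j)$ is bounded, and \eqref{absorbed} is the integral estimate claimed.

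By \eqref{HS} and \eqref{absorbed}, the energy of $f_j$ on every unit ball is now at most $C$. The manifolds $M'_j$ have uniformly bounded geometry, so the mean value inequality for \eqref{ES} bounds $|df_j|$. Interior elliptic estimates for local lifts of $f_j$ to $Y$ then bound $|\nabla df_j|$.

Finally, let $c(j)\to c$. The map $f_j$ has degree $\pm1$, so by \eqref{volumes} the mean of $|\det df_j|$ is at least $c_0$. As $df_j$ is bounded, $|\det df_j|\geq c_0/2$ on a set of volume at least $V_j/C$. That set contains a point with $\Psi+\Theta\leq C/V_j$. A limit $A$ of the differentials at such points is invertible and has $\Psi_c(A)=\Theta(A)=0$. Lemma \ref{linalg} completes the proof.
\end{proof}

\subsection{Passing to the Limit}\label{ssec-limit}
We keep a subsequence with $c(j)\to c$, and write $\ell=c_1^+>0$.

\begin{lemma}\label{limit}
There is a Lipschitz $C^1$ map $f:X'\to\Hy^2$ such that both singular values of $df|_{E_1}$ tend to $\ell$ as $|r|\to\infty$, uniformly in $x$.
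\end{lemma}
\begin{proof}
Fix $s$. By Lemma \ref{tower} and the definition of the gluing, $U'_s$ embeds in $M'_j$ for all large $j$, preserving the metric and the splitting. Lift $f_j|_{U'_s}$ to a map from $Q_s\times\R^2\subset X'$ to $X$. After composing with elements of $G$, these lifts send the origin to a fixed point. By Proposition \ref{stable} and a diagonal argument, they subconverge in $C^1$ on compact sets to a map $\hat f:X'\to X$ whose differential is bounded and Lipschitz.

The function $\Psi_c(d\hat f)$ is Lipschitz and $\Lambda$-invariant. By Fatou's lemma it is integrable on $X'/\Lambda$. This manifold has bounded geometry by Proposition \ref{local}, so $\Psi_c(d\hat f)\to0$ as $|r|\to\infty$. Since $d\hat f$ is bounded, its distance from the zero set of $\Psi_c$ also tends to $0$.

By Lemma \ref{linalg} and the equality $c_1^-=0$, every map in that zero set sends $E_1$ onto $V^1$ or onto $V^2$ by a similarity of ratio $\ell$. The region $\{|r|\geq s\}$ of $X'$ is connected, so for large $s$ the same factor occurs throughout it. We let $f$ be the corresponding component of $\hat f$.
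\end{proof}

\begin{proof}[Proof of Theorem \ref{nonsym}]
Let $0<\delta<\ell$. Choose $s>R$ so that the singular values in Lemma \ref{limit} lie in $[\ell-\delta,\ell+\delta]$ whenever $|r|\geq s$. This region contains the two leaves
$$\mathcal{L}_\pm=\{r_2=\pm s,\ x_2=0\}$$
of $E_1$, both of which we parametrize by $(r_1,x_1)\in\R^2$. By \eqref{metric}, $\mathcal{L}_-$ carries the metric $g_0$ and $\mathcal{L}_+$ carries the metric $g_{t_1}$.

The restrictions $f_\pm:\mathcal{L}_\pm\to\Hy^2$ are local diffeomorphisms of complete surfaces that multiply lengths by at least $\ell-\delta$. So they are covering maps, and hence diffeomorphisms. Consequently
$$h_\delta=\Eq_{t_1}\circ f_+^{-1}\circ f_-:\ (\R^2,g_0)\longrightarrow(\R^2,g_0)$$
is a bi-Lipschitz homeomorphism with constant $(\ell+\delta)/(\ell-\delta)$.

Points of $\mathcal{L}_-$ and $\mathcal{L}_+$ with the same parameters are joined by a segment in the coordinate $r_2$. By \eqref{metric}, its length is at most $2s+|t_2|\cosh1$. As $f$ is Lipschitz, $f_+$ and $f_-$ are at finite distance from each other as maps on $\R^2$. So $f_+^{-1}\circ f_-$ is at finite $g_{t_1}$-distance from the identity, and $h_\delta$ is at finite distance from $\Eq_{t_1}$. Since $\delta$ is arbitrary, Lemma \ref{earth} gives $t_1=0$. This contradicts the choice of $v$.
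\end{proof}

\subsection{Proof of the Main Theorem}\label{ssec-end}
\begin{proof}[Proof of Theorem \ref{main}]
Take $\rho\geq\max(2,1/\epsilon)$, and choose $\Gamma_0$, $\Lambda$ and $v$ as in \S\ref{ssec-tower}. Next, take $R$ so large that the bound in Proposition \ref{local}, with $k=\max(3,\lceil1/\epsilon\rceil)$, is at most $\epsilon$, and that $\eta(R)$ is small enough for Theorem \ref{asph}, Corollary \ref{betti} and Theorem \ref{nonsym}. Lastly, take $j$ so large that $\vol(U_R)\leq\epsilon\vol(M_j)$ and Theorem \ref{nonsym} applies. Put $M=M_j$ and $M'=M'_j$.

Parts \ref{m1} and \ref{m2} hold by construction. Part \ref{m3} follows from Lemma \ref{basic} and from Proposition \ref{poincare}, applied to functions pulled back from $M'$. Part \ref{m4} follows from Theorem \ref{asph}, Lemma \ref{basic} and Corollary \ref{betti}. The first assertion of part \ref{m5} is Theorem \ref{nonsym}.

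For the second assertion we use the quasi-isometric rigidity theorem in the form given in \cite{KL}. It states that a finitely generated group quasi-isometric to a symmetric space $Y$ of non-compact type maps, with finite kernel, onto a cocompact lattice in the isometry group of $Y$, for a suitable scaling of the factors. Since $M'$ is aspherical, $\pi_1(M')$ is torsion-free. If it were quasi-isometric to $Y$, it would therefore act freely, properly and cocompactly on $Y$, and the quotient would be homotopy equivalent to $M'$. We have just excluded this.
\end{proof}

\section{Conclusions and Discussion}\label{sec-concl}
We end with the limits of our argument and some questions about the new manifolds.
\begin{itemize}
\item \textbf{Other models of higher rank}.\\
Theorem \ref{main} concerns the bidisc. It says nothing about irreducible \emph{symmetric spaces} such as $SL_3(\R)/SO(3)$. Our surgery needs a closed totally geodesic submanifold of codimension two whose fundamental group has a centre, so it does not apply to irreducible quotients of $(\Hy^2)^3$ or $\Hy^3\times\Hy^3$ either. We do not address uniform pinching for these.

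\item \textbf{Finite covers}.\\
As $M'$ is aspherical with $b_1(M')=0$, it does not fibre over a circle or a surface. Proposition \ref{poincare} relies on congruence subgroups, however, and gives no information about the finite covers of $M'$. We do not know whether one of them has positive first Betti number, or whether $\pi_1(M')$ is residually finite.

\item \textbf{Linear representations and normal subgroups}.\\
In \S\ref{sec-proof} we used that the harmonic map has degree $\pm1$, whereas the estimates of \S\ref{ssec-bochner} hold for all non-positively curved targets. This raises the question whether $\pi_1(M')$ has any linear representation with infinite image, and whether it satisfies a normal subgroup theorem like the lattice it came from.

\item \textbf{Non-positive curvature}.\\
The sectional curvature of $M'$ is bounded above by a constant that tends to $0$ with $\epsilon$. We do not know whether $M'$ carries a metric of non-positive curvature, smooth or singular.
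\end{itemize}

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}
\bibitem{Ahlfors} L. V. Ahlfors, \emph{Lectures on Quasiconformal Mappings}, Van Nostrand, 1966.
\bibitem{ADK} D. Auroux, S. K. Donaldson and L. Katzarkov, Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves, \emph{Math. Ann.} 326 (2003), 185--203.
\bibitem{ES} J. Eells and J. H. Sampson, Harmonic mappings of Riemannian manifolds, \emph{Amer. J. Math.} 86 (1964), 109--160.
\bibitem{FJ} F. T. Farrell and L. E. Jones, Negatively curved manifolds with exotic smooth structures, \emph{J. Amer. Math. Soc.} 2 (1989), 899--908.
\bibitem{GJ} S. Gelbart and H. Jacquet, A relation between automorphic representations of $GL(2)$ and $GL(3)$, \emph{Ann. Sci. \'Ecole Norm. Sup.} 11 (1978), 471--542.
\bibitem{Gromov78} M. Gromov, Manifolds of negative curvature, \emph{J. Differential Geom.} 13 (1978), 223--230.
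\bibitem{GromovSP} M. Gromov, Stability and pinching, in \emph{Seminari di Geometria} (Bologna, 1990), Univ. Stud. Bologna, 1992.
\bibitem{GT} M. Gromov and W. Thurston, Pinching constants for hyperbolic manifolds, \emph{Invent. Math.} 89 (1987), 1--12.
\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic Forms on $GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.
\bibitem{JY} J. Jost and S.-T. Yau, Harmonic maps and superrigidity, \emph{Proc. Sympos. Pure Math.} 54, Part 1 (1993), 245--280.
\bibitem{KS} D. Kelmer and P. Sarnak, Strong spectral gaps for compact quotients of products of $PSL(2,\R)$, \emph{J. Eur. Math. Soc.} 11 (2009), 283--313.
\bibitem{KL} B. Kleiner and B. Leeb, Groups quasi-isometric to symmetric spaces, \emph{Comm. Anal. Geom.} 9 (2001), 239--260.
\bibitem{Luttinger} K. M. Luttinger, Lagrangian tori in $\R^4$, \emph{J. Differential Geom.} 42 (1995), 220--228.
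\bibitem{Margulis} G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.
\bibitem{MR} Min-Oo and E. A. Ruh, Vanishing theorems and almost symmetric spaces of non-compact type, \emph{Math. Ann.} 257 (1981), 419--433.
\bibitem{MSY} N. Mok, Y.-T. Siu and S.-K. Yeung, Geometric superrigidity, \emph{Invent. Math.} 113 (1993), 57--83.
\bibitem{Mostow} G. D. Mostow, \emph{Strong Rigidity of Locally Symmetric Spaces}, Ann. of Math. Studies 78, Princeton University Press, 1973.
\bibitem{MS} G. D. Mostow and Y.-T. Siu, A compact K\"ahler surface of negative curvature not covered by the ball, \emph{Ann. of Math.} 112 (1980), 321--360.
\bibitem{SU} J. Sacks and K. Uhlenbeck, The existence of minimal immersions of $2$-spheres, \emph{Ann. of Math.} 113 (1981), 1--24.
\bibitem{Stadler} S. Stadler, An obstruction to the smoothability of singular nonpositively curved metrics on $4$-manifolds by patterns of incompressible tori, \emph{Geom. Funct. Anal.} 25 (2015), 1575--1587.
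\bibitem{Thurston} W. P. Thurston, Earthquakes in two-dimensional hyperbolic geometry, in \emph{Low-dimensional Topology and Kleinian Groups}, London Math. Soc. Lecture Note Ser. 112, Cambridge University Press, 1986, 91--112.
\end{thebibliography}

\end{document}
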